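\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Non-integrability of minimising capillary cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every half-space of sufficiently large dimension contains a minimising capillary cone which has an isolated singularity and carries a non-integrable Jacobi field. We use this cone to construct a minimiser of the capillary energy whose distance from its tangent cone, after rescaling, is exactly of order $1/|\log r|$. To our knowledge, such behaviour at a regular area-minimising cone was previously known only in higher codimension. We also show that Hong's cones for the one-phase free boundary problem are all integrable.
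\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Integrability of minimal cones}
\noindent The behaviour of a minimal submanifold near an isolated singularity is governed by the deformation theory of its tangent cone. Call a cone \textit{regular} if its link is smooth and embedded, and \textit{integrable} if every Jacobi field on the link is tangent to a family of minimal links. Allard and Almgren \cite{AA} showed that an integrable regular tangent cone of multiplicity one is unique and is approached at a power rate. Simon \cite{Sim} proved uniqueness without integrability, at the price of a logarithmic rate, and Adams and Simon \cite{AS} showed that this loss can really occur.

As far as we know, all the regular area-minimising cones that have been shown to be non-integrable have codimension at least two. This leaves the question of whether the phenomenon can occur for hypersurfaces. A natural setting for the question is the capillary problem, in which a minimal hypersurface in a half-space meets the boundary at a prescribed angle $\theta$. The case $\theta=\pi/2$ is that of minimal hypersurfaces with a reflection symmetry, and the limit $\theta\to0$ is the one-phase free boundary problem. Our main result settles the question for capillary hypersurfaces.

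\begin{theorem}\label{ThmA}
For every sufficiently large $n$ there is an angle $\theta_n$, with
\[
\cos\theta_n=\left(\sqrt{\frac{8\pi}{27}}+o(1)\right)n^{-3/2},
\]
and a regular minimising capillary cone $\bC\subset\R^{n+1}_{+}$ with contact angle $\theta_n$ which is not integrable. More precisely, $\bC$ has a Jacobi field that is obstructed at second order.
\end{theorem}

\noindent The definitions are given in Section \ref{sec:deform}. The cone is invariant under $O(p)\times O(q)$, where $p+q=n$. Its invariant Jacobi fields form a line, so the obstruction is a single number. We compute this number by placing $\bC$ in a family of cones whose contact angle has a non-degenerate turning point. The freedom to choose the angle is essential to the argument, and we do not obtain a non-integrable minimal hypercone without boundary.

\subsection{Rates of convergence}
The obstruction in Theorem \ref{ThmA} produces a singularity that converges slowly. We write $L$ for the link of $\bC$ and $d_{\mathcal H}$ for Hausdorff distance.

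\begin{theorem}\label{ThmB}
Let $n$ be sufficiently large and let $\theta_n$ and $\bC$ be as in Theorem \ref{ThmA}. There is a minimiser of the capillary energy with angle $\theta_n$ in the unit half-ball whose interface $\Sigma$ is smooth up to the wall away from the origin, has $\bC$ as its unique tangent cone at the origin, and satisfies
\[
\lim_{r\to0}\;|\log r|\;d_{\mathcal H}\big(r^{-1}(\Sigma\cap\partial B_r),L\big)\in(0,\infty).
\]
\end{theorem}

\noindent Thus no power rate of convergence holds for capillary minimisers in general, even when the container is flat, the angle is constant and the tangent cone is regular.

\subsection{One-phase cones}
Carducci and Velichkov \cite{CV} record that it is not known whether every one-phase cone with an isolated singularity is integrable, and that this is open even for the $O(p)\times O(q)$-invariant cones of Hong \cite{Hong}. For Hong's cones the answer is the opposite of that in Theorem \ref{ThmA}.

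\begin{theorem}\label{ThmC}
For all $p,q\geq2$, every one-homogeneous Jacobi field of Hong's cone in $\R^p\times\R^q$ is generated by a rotation. In particular these cones are integrable.
\end{theorem}

\subsection{Existing work on integrability and capillary cones}
The closest work to ours is that of Firester, Tsiamis and Wang \cite{FTW}, who found the first singular minimising capillary cones with $\theta\neq\pi/2$. They classified the $O(p)\times O(q)$-invariant cones that are graphs over the wall and showed that these are parametrised monotonically by the contact angle. Our cones have the same symmetry and topology but are not graphs. Further invariant cones appear in \cite{FT}.

Carducci and Tortone \cite{CT2} have found the exact condition for slow convergence to a cone with closed link, and they study logarithmic rates for the Alt--Phillips problem in \cite{CT1}. Recent non-integrable regular area-minimising cones, all of higher codimension, can be found in \cite{CT2} and \cite{CL}. In codimension one, non-integrable Jacobi fields do occur on cones with a non-isolated singularity; see Sz\'ekelyhidi \cite{Sze}. The case $q=1$ of Theorem \ref{ThmC} is the De Silva--Jerison cone, which is treated in \cite{ESV} and \cite{ERZ}.

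Our proof of minimality uses sub-calibrations in the manner of De Philippis and Paolini \cite{DP}, and yields a capillary analogue of Lawlor's curvature criterion \cite{Law}. Large dimension limits have also been used to construct minimising hypercones by Zhang \cite{Zh}. The ansatz in the proof of Theorem \ref{ThmB} is that of Adams and Simon \cite{AS}. Their theorem assumes that the link is closed, so we give a proof that allows for our nonlinear boundary condition.

\subsection{Conventions}
We write $z$ for the last coordinate of $P\in\R^{n+1}$, $e$ for the corresponding unit vector, and $r=|P|$. The half-space $\R^{n+1}_+=\{z\geq0\}$ is closed and $\Pi=\{z=0\}$ is its \textit{wall}. Balls $B_r$ are centred at the origin. We always put $\sigma=\cos\theta$, where $0<\theta<\pi$. In Sections \ref{sec:calib} and \ref{sec:calcs} the constants $C$ and $\delta$, and those implied by $O(\cdot)$, do not depend on $n$.

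\section{Deformations of capillary cones}\label{sec:deform}
\subsection{General theory}
\begin{definition}[Capillary minimiser]
The \textit{capillary energy} in $B_r$ of a set $E\subset\R^{n+1}_+$ of locally finite perimeter is
\[
\mathcal A(E)=\mathcal H^n(\partial^*E\cap B_r\cap\{z>0\})-\sigma\,\mathcal H^n(\partial^*E\cap B_r\cap\Pi).
\]
The set $E$ is \textit{minimising in $B_r$} if $\mathcal A(E)\leq\mathcal A(E')$ whenever $E'\subset\R^{n+1}_+$ and $E\triangle E'\Subset B_r$.
\end{definition}

\noindent Let $\Sigma$ be the interface between $E$ and its complement in $\R^{n+1}_+$, and let $\nu$ be the outer unit normal of $E$. Where $\Sigma$ is smooth, the Euler--Lagrange equations say that $\Sigma$ is minimal and that $\nu\cdot e=\sigma$ on $\partial\Sigma=\Sigma\cap\Pi$. We call a solution a \textit{capillary hypersurface}. A capillary cone is \textit{regular} if it is smooth and embedded up to the wall away from the origin, and \textit{minimising} if $E$ is minimising in every ball.

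Let $\bC$ be a regular capillary cone with link $L$, invariant under a compact group $\Gamma\subset O(n)$. Choose a $\Gamma$-invariant vector field $V$ on the unit hemisphere that is tangent to the equator and has $V\cdot\nu=1$ along $L$, and let $\Phi_s$ be its flow. With $t=-\log r$, a small function $u(t,\omega)$ determines the hypersurface
\[
\Sigma_u=\{\exp(-t)\,\Phi_{u(t,\omega)}(\omega):\omega\in L\}.
\]
Its boundary lies in $\Pi$. If $\nu_u$ is its normal, then $\Sigma_u$ is a capillary hypersurface exactly when the pair
\[
\cF(u)=\left(-r\dv_{\Sigma_u}\nu_u,\ \frac{\nu_u\cdot e-\sigma}{\sin\theta}\bigg|_{\partial L}\right)
\]
vanishes. The two components are smooth functions of the $2$-jet and the $1$-jet of $u$ respectively, with no explicit dependence on $t$. We expand
\[
\cF(u)=\cP u+\cQ(u,u)+\text{terms of third order},
\]
where $\cP$ is linear and $\cQ$ is bilinear. The usual variation formulae, applied with normal speed $ru$, give
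\[
\cP u=(u_{tt}-nu_t+\cL u,\ \cB u),\qquad \cL=\Delta_L+|A_L|^2+n-1,\qquad \cB=\partial_\eta-b.
\]
Here $A_L$ is the second fundamental form of $L$, $\eta$ is the outer conormal, and $b$ is a smooth invariant function on $\partial L$ whose value we shall not need.

\begin{definition}[Integrability]
A \textit{Jacobi field} is a function $\varphi$ on $L$ with $\cL\varphi=0$ and $\cB\varphi=0$. It is \textit{integrable} if there are functions $u_s$ on $L$ with $\cF(u_s)=0$ and $u_s/s\to\varphi$ in $C^2$ as $s\downarrow0$. The cone is integrable if all of its Jacobi fields are.
\end{definition}

\noindent Given a Jacobi field $\varphi\neq0$, we define a functional on pairs and a number by
\[
\ell(f,g)=\frac{\int_L\varphi f-\int_{\partial L}\varphi g}{\int_L\varphi^2},\qquad \mathcal I(\varphi)=\ell(\cQ(\varphi,\varphi)).
\]
Green's formula shows that $\ell(\cP u)=0$ for every function $u$ on $L$. If $\varphi$ is integrable then $0=\ell(\cF(u_s))=s^2\mathcal I(\varphi)+o(s^2)$. Hence $\mathcal I(\varphi)$ is a second order obstruction to integrability. Note that no symmetry is required of the $u_s$.

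\subsection{Cones at a turning point}
\begin{lemma}\label{lem:fold}
Suppose that $L/\Gamma$ is an interval and that $\partial L$ is a single orbit. Let $\kappa\mapsto U(\kappa)$ be a $C^2$ curve of invariant functions in $C^2(L)$ such that $\Sigma_{U(\kappa)}$ is a capillary cone whose contact angle has cosine $\sigma(\kappa)$. Suppose that
\[
U(\kappa_*)=0,\qquad\varphi:=U'(\kappa_*)\neq0,\qquad\sigma'(\kappa_*)=0,\qquad\sigma''(\kappa_*)\neq0.
\]
Then $\varphi$ spans the space of invariant Jacobi fields, and $\mathcal I(\varphi)\neq0$.
\end{lemma}
\begin{proof}
We differentiate $\cF(U(\kappa))=(0,(\sigma(\kappa)-\sigma)/\sin\theta)$ at $\kappa_*$ to obtain
\[
\cP\varphi=0,\qquad \cP U''(\kappa_*)+2\cQ(\varphi,\varphi)=(0,\sigma''(\kappa_*)/\sin\theta).
\]
On invariant functions $\cL$ is a second order ordinary differential operator that is regular at $\partial L$. An invariant Jacobi field is therefore determined by its constant value on $\partial L$. So $\varphi$ spans these fields and $\int_{\partial L}\varphi\neq0$. Applying $\ell$ to the second equation gives $\mathcal I(\varphi)\neq0$.
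\end{proof}

\section{Input from the theory of calibrations}\label{sec:calib}
\noindent The proofs of Theorems \ref{ThmA} and \ref{ThmB} have four steps.
\begin{enumerate}
\item Show that a capillary hypersurface with scale-invariant bounds on its geometry is minimising once the dimension is large.
\item Construct a family of capillary cones close to quadric cones, for which these bounds do not depend on the dimension.
\item Compute the contact angle along the family and apply Lemma \ref{lem:fold}.
\item Use $\mathcal I(\varphi)\neq0$ to solve $\cF(u)=0$ with $u$ asymptotic to a multiple of $\varphi/t$.
\end{enumerate}
This section deals with step (1).

\begin{proposition}\label{prop:min}
For each $K\geq1$ there is an $n_0$ with the following property. Let $n\geq n_0$ and $|\sigma|\leq1/2$. Let $F$ be a $C^1$ function on $\R^{n+1}_+\cap B_2$ such that $F(0)=0$, $\nabla F(0)=0$, the map $\nabla F$ is $K$-Lipschitz, and
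\[
|\nabla F|\geq r/K,\qquad|\nabla(F|_\Pi)|\geq r/K.
\]
If $\Sigma=\{F=0\}\setminus\{0\}$ is a smooth capillary hypersurface with normal $\nu=\nabla F/|\nabla F|$, then $E=\{F<0\}$ is minimising in $B_1$.
\end{proposition}

\noindent We begin with a tubular neighbourhood adapted to the wall. It is built from the Cahn--Hoffman vector $\mu=\nu-\sigma e$, which is tangent to $\Pi$ along $\partial\Sigma$ and satisfies $|\mu|\leq3/2$ and $\mu\cdot\nu\geq1/2$. Constants in this section depend only on $K$.

\begin{lemma}\label{lem:tube}
There is a $\delta>0$ such that $\Theta(Q,s)=Q+s\mu(Q)$ is a diffeomorphism from $\{Q\in\Sigma\cap B_{3/2},\ |s|<\delta|Q|\}$ onto a relatively open subset $\mathcal U$ of $\R^{n+1}_+$. Moreover $\Theta(Q,s)\in\Pi$ if and only if $Q\in\Pi$. If $\nu$ and $\mu$ are extended to $\mathcal U$ independently of $s$, then $s$ has the sign of $F$ and
\begin{equation}\label{eqn:tube}
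\nabla s=\frac{\nu}{\mu\cdot\nu},\qquad|\dv\mu|\leq\frac{Cn|s|}{r^2}.
\end{equation}
\end{lemma}
\begin{proof}
For $Q,Q'\in\Sigma$, the hypotheses and Taylor's theorem give
\begin{equation}\label{eqn:reach}
|\nu(Q)-\nu(Q')|\leq C\frac{|Q-Q'|}{|Q|},\qquad|(Q'-Q)\cdot\nu(Q)|\leq C\frac{|Q-Q'|^2}{|Q|}.
\end{equation}
In particular the eigenvalues $k_i$ of $A=d\nu$ satisfy $|k_i|\leq C/|Q|$.

We claim that $|\mu(Q)\cdot e|\leq Cz(Q)/|Q|$ on $\Sigma\cap B_{3/2}$. It is enough to consider the case where $z(Q)/|Q|$ is small. The projection $\bar Q$ of $Q$ to $\Pi$ has $|F(\bar Q)|\leq K|Q|z(Q)$. Following a gradient line of $\pm F|_\Pi$ from $\bar Q$, we reach a point $Q'\in\partial\Sigma$ within distance $Cz(Q)$. As $\mu(Q')\cdot e=0$, the claim follows from (\ref{eqn:reach}). Thus $z(\Theta(Q,s))$ lies between $z(Q)/2$ and $2z(Q)$ when $\delta$ is small.

The derivative of $\Theta$ is $1+sA$ on $T_Q\Sigma$ and sends $\partial_s$ to $\mu$. So $\Theta$ is a local diffeomorphism of manifolds with boundary. If $\Theta(Q,s)=\Theta(Q',s')$, then $|Q-Q'|+|s'|\leq C\delta|Q|$ and
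\[
Q'-Q=(s-s')\mu(Q)+s'(\nu(Q)-\nu(Q')).
\]
Taking the inner product with $\nu(Q)$ and using (\ref{eqn:reach}) gives $|s-s'|\leq C\delta|Q-Q'|$. The same identity then gives $|Q-Q'|\leq C\delta|Q-Q'|$. Hence $\Theta$ is injective for small $\delta$.

The level sets of $s$ have normal $\nu$ and $\mu\cdot\nabla s=1$, which gives the formula for $\nabla s$. Since $\sum k_i=0$, we have
\[
\dv\mu=\sum_i\frac{k_i}{1+sk_i}=-s\sum_i\frac{k_i^2}{1+sk_i},
\]
and (\ref{eqn:tube}) follows. The statement about signs follows from the expansion $F(\Theta(Q,s))=s|\nabla F(Q)|\,\mu\cdot\nu+O(s^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:min}]
We work in $(\R^{n+1}_+\cap B_1)\setminus\{0\}$. Put $c=1/32$ and $m=cn/4$. For large $n$ the subset $\mathcal V=\{m|s|\leq r\}$ of $\mathcal U$ is closed in this region. Let $h=ms/r$ on $\mathcal V$, and let $h=\pm1$ be the sign of $F$ elsewhere. Then $h$ is locally Lipschitz. With $\hat P=P/r$, define
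\[
g=\frac{\hat P\cdot\nu}{\mu\cdot\nu},\qquad Y=\sigma e+(1-h^2)(1-chg)\mu+ch\hat P,
\]
where the middle term of $Y$ is zero outside $\mathcal V$. Note that $|g|\leq2$. We have $Y=\nu$ on $\Sigma$ and $Y\cdot e=\sigma$ on $\Pi$.

We first show that $|Y|\leq1$. This is clear outside $\mathcal V$. On $\mathcal V$ we write
\[
Y=(1-h^2)\nu+h^2\sigma e+chW,\qquad W=\hat P-(1-h^2)g\mu,
\]
where $|W|\leq4$ and $W\cdot\nu=h^2\hat P\cdot\nu$. The component of $Y$ along $\nu$ has size at most $1-h^2/4$. The orthogonal component has size at most $h^2/2+4c|h|\leq5|h|/8$. Thus
\[
|Y|^2\leq1-\tfrac12h^2+\tfrac1{16}h^4+\tfrac{25}{64}h^2\leq1.
\]

Next we show that $\dv Y$ has the sign of $F$. Outside $\mathcal V$ we have $\dv Y=cnh/r$. In the interior of $\mathcal V$, Equation (\ref{eqn:tube}) and the fact that $\nu$ is constant in the direction $\mu$ give
\[
r\mu\cdot\nabla h=m+O(|h|),\qquad r\hat P\cdot\nabla h=mg-h,
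\]
\[
r\mu\cdot\nabla g=O(1),\qquad r\dv\mu=O(|h|).
\]
Therefore
\begin{align*}
r\dv Y&=m(-2h-cg+3ch^2g)+cmg+cnh+O(|h|)\\
&=h\big(cn-2m+3cmhg+O(1)\big).
\end{align*}
The last bracket is at least $cn/4-C$, which is positive for large $n$.

Now let $E\triangle E'\Subset B_1$. The field $Y$ is bounded and $\dv Y$ is integrable, so a cut-off at the origin justifies the Gauss--Green formula
\[
0\leq\int(\chi_{E'}-\chi_E)\dv Y=\int_{\partial^*E'\cap B_1}Y\cdot\nu_{E'}-\int_{\partial^*E\cap B_1}Y\cdot\nu_E.
\]
On the wall both outer normals are $-e$, so both integrands equal $-\sigma$ there. Off the wall the first integrand is at most $1$ and the second equals $1$. Hence $\mathcal A(E')\geq\mathcal A(E)$.
\end{proof}

\section{Calculations for $O(p)\times O(q)$-invariant cones}\label{sec:calcs}
\noindent We now carry out steps (2) and (3). We fix
\[
q=\lfloor n/2\rfloor,\qquad p=n-q,\qquad N=n-1,\qquad\beta=q/N,\qquad\varepsilon=N^{-1/2},
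\]
so that $\beta=1/2+O(1/N)$. Let $\Gamma=O(p)\times O(q)$, write $P=(x,y,z)\in\R^p\times\R^q\times\R$, and put $R^2=|x|^2+|y|^2$. For $\kappa>0$ we look for a cone of the form
\begin{equation}\label{eqn:cone}
\bC_\kappa=\{|y|^2=R^2w(\xi),\ 0\leq\xi\leq1\},\qquad\xi=\sqrt\kappa\,z/R,
\end{equation}
where $0<w<1$ on $[0,1)$ and $w(1)=0$.

\subsection{The profile equation}
\begin{lemma}\label{lem:ode}
Let $S=\kappa+\xi^2$ and
\[
G[w]=w\,\frac{2(1-w)(Sw''+\xi w'+2-2w)+S(w')^2}{4w(1-w)+S(w')^2}.
\]
The part of $\bC_\kappa$ where $\xi<1$ is minimal if and only if
\begin{equation}\label{eqn:ode}
G[w]+N\left(w-\tfrac12\xi w'-\beta\right)=0.
\end{equation}
\end{lemma}
\begin{proof}
On the unit sphere write $(|x|,|y|,z)=(\cos\vartheta,\sin\vartheta,\sinh\tau)/\cosh\tau$. The area of the hypersurface $\vartheta=\vartheta(\tau)$ is a constant multiple of
\[
\int(\cosh\tau)^{-N}\cos^{p-1}\vartheta\,\sin^{q-1}\vartheta\,\sqrt{1+\vartheta_\tau^2}\;d\tau,
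\]
whose Euler--Lagrange equation is
\[
\frac{\vartheta_{\tau\tau}}{1+\vartheta_\tau^2}=N\tanh\tau\;\vartheta_\tau+(q-1)\cot\vartheta-(p-1)\tan\vartheta.
\]
We put $w=\sin^2\vartheta$ and multiply by $\sin\vartheta\cos\vartheta$ to get
\[
\frac{2w(1-w)w_{\tau\tau}-(1-2w)w_\tau^2}{4w(1-w)+w_\tau^2}+1-w=\frac N2\tanh\tau\;w_\tau+q-Nw.
\]
As $\xi=\sqrt\kappa\sinh\tau$, we have $w_\tau^2=S(w')^2$, $w_{\tau\tau}=Sw''+\xi w'$ and $\tanh\tau\,w_\tau=\xi w'$. The left-hand side then simplifies to $G[w]$.
\end{proof}

\noindent The coefficient of $N$ in (\ref{eqn:ode}) vanishes for $w_0=\beta(1-\xi^2)$, which describes a quadric cone. Substitution gives
\begin{equation}\label{eqn:Gw0}
G[w_0]=\frac{(1-\beta)(1-\beta-\beta\kappa)(1-\xi^2)}{1-\beta+(2\beta-1+\beta\kappa)\xi^2}.
\end{equation}
We shall solve the derivative of (\ref{eqn:ode}). Viewing $G$ as a function of $(\xi,w,w',w'')$, we write
\[
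\frac{d}{d\xi}G[w]=aw'''+\Psi[w],\qquad\lambda=\frac{\xi}{2a},
\]
where
\[
a=\frac{2w(1-w)S}{4w(1-w)+S(w')^2},\qquad\Psi=G_\xi+G_ww'+G_{w'}w''.
\]
In order to control derivatives with respect to $\kappa$, we allow $\kappa$ to range over the complex disc $D=\{|\kappa-1/\sqrt3|<\delta\}$. We take $w=w_0+v$, with $v$ in the complex Banach space
\[
\mathcal X=\{v\in C^2[0,1]:v(1)=v'(1)=0\},\qquad\|v\|=\sup|v''|+\varepsilon^{-1}|v'(0)|.
\]
Note that $|v|\leq(1-\xi)^2\|v\|$ and $|v'|\leq\min\{1,\xi+\varepsilon\}\|v\|$.

\begin{lemma}\label{lem:coeff}
If $\delta$ is small, $n$ is large, $\kappa\in D$ and $\|v\|<\delta$, then
\begin{enumerate}[(i)]
\item $C^{-1}\xi/(1-\xi)\leq\Re\lambda\leq|\lambda|\leq C\xi/(1-\xi)$,
\item $|\Psi[w]-\Psi[w_0]|\leq C(\xi+\varepsilon)\|v\|$,
\item $\Psi[w_0]=-(1-\kappa^2)\xi(1+\kappa\xi^2)^{-2}+O(\xi/N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\beta=1/2$ and $v=0$, the denominator of $G$ is $1+\kappa\xi^2$. Under our hypotheses it is therefore bounded away from zero. Similarly $a/(1-\xi)$ is uniformly close to a fixed positive continuous function on $[0,1]$, which gives (i).

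The rational function $G$ is even under $(\xi,w')\mapsto(-\xi,-w')$, so $\Psi$ is odd. Hence $\Psi=\xi\Psi_1+w'\Psi_2$, where each $\Psi_i$ is a polynomial in $(\kappa,\xi,w,w',w'')$ divided by the square of the denominator of $G$. This gives (ii). Since $w_0'''=0$, we obtain (iii) by differentiating (\ref{eqn:Gw0}).
\end{proof}

\begin{lemma}\label{lem:exist}
For large $n$ there is a holomorphic map $D\to\mathcal X$, $\kappa\mapsto v_\kappa$, such that $w=w_0+v_\kappa$ solves (\ref{eqn:ode}) and $\|v_\kappa\|\leq CN^{-1}\log N$. The function $v_\kappa$ is real when $\kappa$ is real. Furthermore, $w'(0)=Z(0)$, where
\begin{equation}\label{eqn:Z}
Z(\xi)=-\frac2N\int_\xi^1k(\xi,\zeta)\Psi[w](\zeta)\,d\zeta,\qquad k(\xi,\zeta)=N\lambda(\zeta)\exp\left(-N\int_\xi^\zeta\lambda\right).
\end{equation}
\end{lemma}
\begin{proof}
Given $\kappa\in D$ and $\|v\|<\delta$, define $Z$ by (\ref{eqn:Z}). By Lemma \ref{lem:coeff}(i) we have $\int_\xi^1k\,d\zeta=1$ and $\int_\xi^1|k|\,d\zeta\leq C$. So $Z$ extends continuously to $\xi=1$. On $[0,1)$ it satisfies
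\begin{equation}\label{eqn:Zode}
Z'=\lambda(NZ+2\Psi).
\end{equation}
To estimate $Z$ we substitute $s=N\int_\xi^\zeta\Re\lambda$. Then $|k|\,d\zeta\leq C\exp(-s)\,ds$ and $s\geq N(\zeta^2-\xi^2)/C$, so that $\zeta\leq\xi+C\varepsilon\sqrt s$. As $|\Psi(\zeta)|\leq C(\zeta+\varepsilon)$, we find
\begin{equation}\label{eqn:Zbound}
|Z(\xi)|\leq\frac CN\int_0^\infty(\xi+\varepsilon+\varepsilon\sqrt s)\exp(-s)\,ds\leq\frac{C(\xi+\varepsilon)}N.
\end{equation}

Now define $\tilde v$ by $\tilde v(1)=0$ and $\tilde v'(\xi)=\xi\int_\xi^1\zeta^{-2}Z(\zeta)\,d\zeta$. Then
\[
\tilde v''=\int_\xi^1\frac{Z}{\zeta^2}\,d\zeta-\frac Z\xi,\qquad\tilde v'-\xi\tilde v''=Z,\qquad\tilde v'''=-\frac{Z'}\xi.
\]
By (\ref{eqn:Zbound}), the first formula gives $|\tilde v''|\leq CN^{-1}\log N$ on $[\varepsilon,1]$. On $(0,\varepsilon]$, the third formula and (\ref{eqn:Zode}) give $|\tilde v'''|\leq C\varepsilon$. So $\tilde v$ is $C^2$ up to $\xi=0$ with the same bound on $\tilde v''$. The second formula gives $\tilde v'(0)=Z(0)=O(\varepsilon/N)$. Hence $\tilde v\in\mathcal X$ and $\|\tilde v\|\leq CN^{-1}\log N$.

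The map $(\kappa,v)\mapsto\tilde v$ is bounded and its point values are holomorphic, so it is holomorphic. By Cauchy's estimate it is a contraction of the ball $\|v\|\leq\delta/2$ for large $n$, uniformly in $\kappa$. The fixed point $v_\kappa$ is the uniform limit of the iterates of $0$. It is therefore holomorphic in $\kappa$, and real for real $\kappa$.

At the fixed point, $w'-\xi w''=Z$ and $w'''=-Z'/\xi$. The derivative of the left-hand side of (\ref{eqn:ode}) is then $-aZ'/\xi+\Psi+NZ/2$, which is zero by (\ref{eqn:Zode}). The left-hand side itself vanishes at $\xi=1$, because $w(1)=0$ and $w'(1)=-2\beta$. Thus (\ref{eqn:ode}) holds on $[0,1]$.
\end{proof}

\subsection{Computing the contact angle}
Let $\kappa\in D$ be real and let $w=w_0+v_\kappa$. The bound on $v_\kappa$ shows that $0<w<1$ on $[0,1)$. As $w'(1)\neq0$, extending $w$ past $\xi=1$ by its quadratic Taylor polynomial shows that $\bC_\kappa\setminus\{0\}$ is a $C^2$ hypersurface, including where $y=0$. It is minimal by Lemma \ref{lem:ode} and continuity, and so it is smooth in the interior. It is smooth up to the wall because (\ref{eqn:ode}) is regular at $\xi=0$.

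If we instead extend $v_\kappa$ by zero, then $\bC_\kappa$ is the zero set of
\begin{equation}\label{eqn:F}
F=\beta|x|^2-(1-\beta)|y|^2-\beta\kappa z^2+R^2v_\kappa(\sqrt\kappa\,z/R).
\end{equation}
With $E=\{F<0\}$, the value of $\nu\cdot e$ on the wall is the constant
\begin{equation}\label{eqn:sigma}
\sigma(\kappa)=\frac{\sqrt\kappa\,w'(0)}{\sqrt{4w(0)(1-w(0))+\kappa w'(0)^2}}.
\end{equation}
So $\bC_\kappa$ is a regular capillary cone. The expression under the lower square root tends to $1$ as $n\to\infty$, so (\ref{eqn:sigma}) defines a holomorphic function on $D$.

\begin{lemma}\label{lem:angle}
As $n\to\infty$ we have $N^{3/2}\sigma(\kappa)\to\sqrt{2\pi}\,\kappa(1-\kappa^2)$, uniformly on $D$.
\end{lemma}
\begin{proof}
We put $\zeta=\varepsilon\rho$ in (\ref{eqn:Z}) to get
\[
N^{3/2}w'(0)=-2\int_0^{1/\varepsilon}\varepsilon k(0,\varepsilon\rho)\,\frac{\Psi(\varepsilon\rho)}{\varepsilon}\,d\rho.
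\]
For $\rho$ in a bounded interval $[0,M]$, we have $a(\varepsilon\rho)\to\kappa/2$ because $\|v_\kappa\|\to0$. Together with Lemma \ref{lem:coeff} this gives the uniform limits
\[
\varepsilon k(0,\varepsilon\rho)\to\frac\rho\kappa\exp\left(-\frac{\rho^2}{2\kappa}\right),\qquad\frac{\Psi(\varepsilon\rho)}\varepsilon\to-(1-\kappa^2)\rho.
\]
The substitution used for (\ref{eqn:Zbound}) bounds the contribution of $\rho\geq M$ by
\[
C\int_{M^2/C}^\infty(1+\sqrt s)\exp(-s)\,ds,
\]
independently of $n$ and $\kappa$. Hence
\[
N^{3/2}w'(0)\to2(1-\kappa^2)\int_0^\infty\frac{\rho^2}\kappa\exp\left(-\frac{\rho^2}{2\kappa}\right)d\rho=\sqrt{2\pi\kappa}\,(1-\kappa^2),
\]
and the result follows from (\ref{eqn:sigma}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The functions in Lemma \ref{lem:angle} are holomorphic, so their derivatives converge as well. The function $\kappa(1-\kappa^2)$ has a non-degenerate maximum at $1/\sqrt3$. So for large $n$ there is a real $\kappa_*=1/\sqrt3+o(1)$ with
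\[
\sigma'(\kappa_*)=0,\qquad\sigma''(\kappa_*)<0,\qquad N^{3/2}\sigma(\kappa_*)=\sqrt{8\pi/27}+o(1).
\]
We take $\bC=\bC_{\kappa_*}$ and $\cos\theta_n=\sigma(\kappa_*)$.

The last term of (\ref{eqn:F}) is $C^{1,1}$, since $v=v_{\kappa_*}$ vanishes to first order at $\xi=1$. Its Hessian has the entries
\[
2v-2\xi v'+\xi^2v'',\qquad\sqrt{\kappa_*}\,(v'-\xi v''),\qquad\kappa_*v''
\]
in the $(R,z)$-plane, and is $2v-\xi v'$ times the identity on the orthogonal complement. Its operator norm is therefore $O(\|v\|)=o(1)$. The eigenvalues of the Hessian of the remaining terms tend to $1$, $-1$ and $-1/\sqrt3$. Thus $F$ satisfies the hypotheses of Proposition \ref{prop:min} with $K=4$, and $\bC$ is minimising for large $n$.

It remains to check the hypotheses of Lemma \ref{lem:fold}. The quotient $L/\Gamma$ is the interval $0\leq\xi\leq1$ and $\partial L$ is the orbit $\xi=0$. We use the $C^2$ extension of $w$ described above. By the implicit function theorem, for $\kappa$ near $\kappa_*$ we have $\bC_\kappa\setminus\{0\}=\Sigma_{U(\kappa)}$, where $U$ is invariant and jointly $C^2$ in $(\kappa,\omega)$. Near $\partial L$ the function $U$ is jointly smooth, by smooth dependence for the regular equation (\ref{eqn:ode}). Away from $\partial L$ we apply interior Schauder estimates to the difference quotients in $\kappa$ of $U$ and of $\partial_\kappa U$. It follows that $\kappa\mapsto U(\kappa)$ is a $C^2$ curve in $C^j(L)$ for every $j$.

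Finally, the points of $\bC_\kappa$ with $y=0$ satisfy $z=|x|/\sqrt\kappa$, and the normal there lies in the plane spanned by $x$ and $e$. These points move with non-zero normal speed, so $\varphi=U'(\kappa_*)\neq0$. Lemma \ref{lem:fold} now shows that $\varphi$ is a Jacobi field with $\mathcal I(\varphi)\neq0$.
\end{proof}

\section{Applications to the rate of convergence}\label{sec:rate}
\noindent In this section $n$ is fixed and constants may depend on $\bC$. The obstruction $\mathcal I$ satisfies $\mathcal I(c\varphi)=c\,\mathcal I(\varphi)$ for real $c\neq0$, so we may rescale $\varphi$ to arrange that $\mathcal I(\varphi)=-n$. All functions are $\Gamma$-invariant.

\subsection{The linear problem}
Fix $\alpha\in(0,1)$. For $T\geq2$, let $C^{j,\alpha}_\gamma$ be the space of functions on $[T,\infty)\times L$ for which the norm
\[
\sup_{\tau\geq T}\tau^\gamma\|u\|_{C^{j,\alpha}([\tau,\tau+1]\times L)}
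\]
is finite. We use the same notation on $[T,\infty)\times\partial L$ and on $[T,\infty)$. Let $\mathcal Y$ be the space of pairs $(f,g)$ with $f\in C^{0,\alpha}_{5/2}$ in the interior and $g\in C^{1,\alpha}_{5/2}$ on the boundary. We apply $\ell$ at each value of $t$.

\begin{lemma}\label{lem:linear}
If $\mathbf f\in\mathcal Y$ and $\ell(\mathbf f)=0$, then $\cP v=\mathbf f$ has a solution $v\in C^{2,\alpha}_{5/2}$ that depends linearly on $\mathbf f$ and satisfies $\|v\|\leq C\|\mathbf f\|$, with $C$ independent of $T$.
\end{lemma}
\begin{proof}
We extend $\mathbf f$ past $t=T$ by a higher order reflection in $t$, and decompose it with a partition of unity in $t$. Both operations preserve the condition $\ell(\mathbf f)=0$. It is then enough to take $\mathbf f=(f,g)$ supported in $|t-\tau|\leq1$ and to find a solution on $\R\times L$ with
\begin{equation}\label{eqn:decay}
\|v\|_{C^{2,\alpha}([t,t+1]\times L)}\leq C\exp(-\delta|t-\tau|)\big(\|f\|_{C^{0,\alpha}}+\|g\|_{C^{1,\alpha}}\big).
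\end{equation}
Indeed, summing these bounds preserves polynomial weights.

Using a fixed extension operator, choose $v_0\in C^{2,\alpha}$ supported in $|t-\tau|\leq2$ with $\cB v_0=g$. As $\cB\varphi=0$, we can make $v_0$ orthogonal to $\varphi$ for each $t$. Then $\ell(\cP v_0)=0$. Subtracting $\cP v_0$, we may assume that $g=0$ and that $f$ is orthogonal to $\varphi$ for each $t$.

We expand $f$ in invariant eigenfunctions, $\cL\varphi_j=-\mu_j\varphi_j$ and $\cB\varphi_j=0$. By Lemma \ref{lem:fold}, the $\mu_j$ that occur are bounded away from zero. It follows that there is a $\delta>0$ such that
\[
|\zeta^2-n\zeta-\mu_j|\geq C^{-1}\qquad\text{for all $j$ and all $\zeta\in\mathbb C$ with }|\Re\zeta|\leq\delta.
\]
To see this, use the real part when $\operatorname{Im}\zeta$ is small and the imaginary part otherwise. The Fourier transform in $t$ now gives a single solution $v$ for which both $\exp(\pm\delta(t-\tau))v$ have $L^2$-norm at most $C\|f\|_{L^2}$. Local elliptic estimates for the Robin problem then yield (\ref{eqn:decay}).
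\end{proof}

\subsection{A slowly converging minimiser}
\begin{lemma}\label{lem:slow}
For large $T$ there is a solution of $\cF(u)=0$ on $[T,\infty)\times L$ with $u-\varphi/t\in C^{2,\alpha}_{3/2}$.
\end{lemma}
\begin{proof}
We have $\ell(\cQ(\varphi,\varphi)+n(\varphi,0))=0$. By the Fredholm alternative for invariant functions, there is a smooth $\psi$ on $L$ with
\[
\cP\psi+\cQ(\varphi,\varphi)=-n(\varphi,0).
\]
We look for $u=s\varphi+s^2\psi+v$, where $s(t)=t^{-1}+\rho(t)$. The unknown $(\rho,v)$ lies in the closed unit ball of the space with norm
\[
\sup t^{3/2}|\rho|+\|\rho'\|_{C^{1,\alpha}_{5/2}}+\|v\|_{C^{2,\alpha}_{5/2}}.
\]
Substitution gives
\[
\cF(u)=(s''-ns'-ns^2)(\varphi,0)+\cP v+\cR,
\]
where
\[
\cR=\big((s^2)''-n(s^2)'\big)(\psi,0)+\big(\cF(u)-\cP u-s^2\cQ(\varphi,\varphi)\big).
\]
On the unit ball, $s=O(t^{-1})$ and $s',s''=O(t^{-2})$ in local H\"older norms. The $2$-jet of $u$ thus differs from $s$ times that of $\varphi$ by $O(t^{-2})$. Taylor's theorem shows that $\cR=O(t^{-3})$, and that the derivative of $\cR$ in a direction of norm one is $O(t^{-7/2})$.

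The equation $\cF(u)=0$ holds if
\begin{align*}
\cP v&=\ell(\cR)(\varphi,0)-\cR,\\
\left(\partial_t-n\right)\left(\partial_t+\frac2t\right)\rho&=n\rho^2-\frac2{t^3}+\frac{2\rho'}t-\frac{2\rho}{t^2}-\ell(\cR).
\end{align*}
As maps from the unit ball to $\mathcal Y$ and $C^{0,\alpha}_{5/2}$, the right-hand sides have size and Lipschitz constant $O(T^{-1/2})$. The first is annihilated by $\ell$, so Lemma \ref{lem:linear} applies to it. The operator in the second equation has the right inverse $f\mapsto\rho$ given by
\[
f_1(t)=-\int_t^\infty\exp(n(t-\tau))f(\tau)\,d\tau,\qquad\rho(t)=\frac1{t^2}\int_T^t\tau^2f_1(\tau)\,d\tau.
\]
If $f\in C^{0,\alpha}_{5/2}$, then $f_1\in C^{1,\alpha}_{5/2}$, $\rho=O(t^{-3/2})$ and $\rho'=f_1-2\rho/t\in C^{1,\alpha}_{5/2}$, with bounds independent of $T$. For large $T$ the contraction mapping theorem provides the solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
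Let $u$ be given by Lemma \ref{lem:slow}. By elliptic regularity $\Sigma_u$ is a capillary hypersurface that is smooth up to the wall. After a dilation, which translates $t$, we may assume that $u$ is defined for $r\leq2$ and has arbitrarily small $C^2$-norm.

Extend $u$ from $L$ to the hemisphere by a bounded linear extension operator, and put $\Xi(r\omega)=r\,\Phi_{u(-\log r,\omega)}(\omega)$. The quantity $|D\Xi-\mathrm{Id}|+r|D^2\Xi|$ is then as small as we wish. So $\Xi$ is a diffeomorphism of the punctured half-ball that preserves the wall and carries $\bC$ to $\Sigma_u$. Since the function $F$ in (\ref{eqn:F}) satisfies the hypotheses of Proposition \ref{prop:min} with $K=4$, the function $F\circ\Xi^{-1}$ satisfies them with $K=8$. Hence $\Sigma=\Sigma_u$ bounds a set that is minimising in $B_1$, provided $n$ is large.

As $u\to0$ in $C^{2,\alpha}$, the cone $\bC$ is the unique tangent cone of $\Sigma$ at the origin. Finally, $V\cdot\nu=1$ along $L$, so
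\[
d_{\mathcal H}\big(r^{-1}(\Sigma\cap\partial B_r),L\big)=(1+o(1))\max_L|u(-\log r,\cdot)|=\frac{\max_L|\varphi|+o(1)}{|\log r|}.\qedhere
\]
\end{proof}

\section{The one-phase problem and other integrability problems}\label{sec:AOB}
\subsection{Hong's cones}
Let $p,q\geq2$ be arbitrary, let $n=p+q$, and write $|x|=r\cos\vartheta$ and $|y|=r\sin\vartheta$ on $\R^p\times\R^q$. Put
\[
m=\cos^{p-1}\vartheta\,\sin^{q-1}\vartheta,\qquad\mathcal Dg=m^{-1}(mg')'+(n-1)g.
\]
Let $f$ be the solution of $\mathcal Df=0$ with $f(0)=1$ and $f'(0)=0$, and let $\vartheta_0\in(0,\pi/2)$ be its first zero. Up to a constant factor, Hong's cone is the harmonic function $rf(\vartheta)$ on $\{\vartheta<\vartheta_0\}$; see \cite{Hong} and \cite{FTW}. Its one-homogeneous Jacobi fields are the one-homogeneous harmonic functions $J$ on this domain that satisfy the linearised free boundary condition
\[
\partial_\vartheta J=H J\quad\text{on }\{\vartheta=\vartheta_0\},\qquad H=f''(\vartheta_0)/f'(\vartheta_0).
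\]
We first locate the free boundary. As in \cite{FTW}, the barrier is the function whose graph is half of a Lawson cone.

\begin{lemma}\label{lem:zero}
We have $\sin^2\vartheta_0>q/(n-1)$.
\end{lemma}
\begin{proof}
Define $g$ by $rg(\vartheta)=(q|x|^2-(p-1)|y|^2)^{1/2}$, so that $g^2=q-(n-1)\sin^2\vartheta$. We compute
\[
\Delta(rg)=-(p-1)(n-1)|y|^2(rg)^{-3}.
\]
So $\mathcal Dg<0$ wherever $\vartheta>0$ and $g>0$. If the lemma were false, then $m(g'f-gf')$ would vanish at $0$ and be strictly decreasing on $(0,\vartheta_0)$. But $g'f\to0$ at $\vartheta_0$, even if $g(\vartheta_0)=0$. The limit at $\vartheta_0$ is thus $-mgf'\geq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
We expand a Jacobi field in products of spherical harmonics of degree $j$ on $S^{p-1}$ and degree $k$ on $S^{q-1}$. Each coefficient is a multiple of the solution $g_{jk}$ of
\[
\mathcal Dg=V_{jk}\,g,\qquad V_{jk}=\frac{j(j+p-2)}{\cos^2\vartheta}+\frac{k(k+q-2)}{\sin^2\vartheta},
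\]
that is bounded at $\vartheta=0$. The function $g_{00}=f$ does not satisfy the boundary condition, as $f(\vartheta_0)=0\neq f'(\vartheta_0)$. For $(j,k)\neq(0,0)$, Sturm comparison shows that $g_{jk}$ has no zero in $(0,\vartheta_0]$ and that
\[
H_{jk}=g_{jk}'(\vartheta_0)/g_{jk}(\vartheta_0)
\]
is strictly increasing in $j$ and in $k$. We have to show that $H_{jk}=H$ only when $j=k=1$.

Using $\mathcal Df=0$, one checks by differentiation that, up to scale,
\[
g_{11}=f',\qquad g_{20}=p\tan\vartheta\,f'-(n-1)f,\qquad g_{02}=q\cot\vartheta\,f'+(n-1)f.
\]
Hence $H_{11}=H$ and
\[
H_{20}-H=\frac{p\sec^2\vartheta_0-(n-1)}{p\tan\vartheta_0},\qquad H_{02}-H=\frac{n-1-q\csc^2\vartheta_0}{q\cot\vartheta_0}.
\]
Both differences are positive by Lemma \ref{lem:zero}, which also reads $\cos^2\vartheta_0<(p-1)/(n-1)$. By monotonicity, $H_{jk}<H$ if $j+k=1$, and $H_{jk}>H$ if $j+k\geq2$ and $(j,k)\neq(1,1)$. The fields of type $(1,1)$ are spanned by the functions $(x_i\partial_{y_l}-y_l\partial_{x_i})(rf)$, and these are generated by rotations.
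\end{proof}

\subsection{Other integrability problems}
We have not made the dimension in Theorem \ref{ThmA} explicit. Lemmas \ref{lem:fold} and \ref{lem:slow} do not use the size of $n$, so a non-degenerate turning point in any dimension gives a capillary hypersurface with logarithmic convergence. It would be interesting to know whether there is a minimising example in $\R^8_+$.

The angles $\theta_n$ tend to $\pi/2$ but never equal it. Whether a regular area-minimising hypercone in $\R^{n+1}$, or a one-phase cone with an isolated singularity, can fail to be integrable remains open.

\end{document}
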